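# On the fluctuations of random polytopes generated by log-concave and heavy-tailed distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the convex hull of $n$ independent points in $\mathbb R^d$ whose density is comparable to a density $f$ with $f^{-1/(d+1)}$ convex. This class contains every log-concave law and many heavy-tailed ones, with no symmetry or smoothness required. Let $N$ be the expected number of vertices. We prove that each face number, and $n$ times the probability that a new point falls outside the hull, has variance of order $N$. After standardization, each is within $O(N^{-\gamma})$ of the normal law, uniformly over the class. The central limit theorem holds exactly when $N\to\infty$. For log-concave laws we prove the sharp bound $N\ge c(\log\log n)^{d-1}$, so the central limit theorem holds for all of them. The proof treats the sample points as constraints of a dual problem and bounds the mean-square sensitivity of the hull to a new point by the expected number of active points.

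## I. Introduction

Convex hulls of random samples occur in multivariate statistics, in the average-case analysis of algorithms and in optimization with sampled constraints. A basic question is for which sampling distributions their face numbers and probability content are asymptotically normal, and with what variance.

For uniform samples, central limit theorems go back to Groeneboom [3]. They were obtained for smooth bodies in [4], [5], for polytopes in [6], and for all planar bodies in [7], [8]. A variance lower bound for all convex bodies is proved in [9].

Non-uniform samples have been treated one family at a time. Bárány and Vu [10] settled the Gaussian case. Later work covers weighted smooth bodies [11] and the rotationally invariant beta and generalized gamma laws [12], [13]. Recently, Pafis and Pandis [14] obtained variance lower bounds for rotationally invariant log-concave laws with full support. Some restriction is necessary, since for Student laws the expected number of vertices stays bounded [15]. We know of neither a central limit theorem nor a variance estimate of the correct order for a general log-concave law, even in the plane. This paper provides both, for a larger class.

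Our problem resembles one studied by Falsone, Margellos, Zizzo, Prandini and Garatti [1]. To decide how likely a new agent is to change a resource allocation, they pass to the dual program, where agents become sampled constraints. A change of solution becomes a constraint violation, whose probability is governed by the number of active agents. The points of a random polytope play a similar role. Fluctuations require the second moment of the *size* of the change, and this size has no uniform bound, because one new point can destroy a large part of the boundary.

We overcome this in two steps. First, the ratio-of-uniforms transformation from random variate generation [16], [17] turns halfspaces into caps of a convex body in $\mathbb R^{d+1}$, all passing through one boundary point. Second, we show that caps whose dual variables are separated behave like disjoint sets in $L^p$, for some $p>2$. This holds even when they all share a point.

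Our families of caps are a dual form of the economic cap coverings of Bárány and Larman [18]. Bounding the variance of a random polytope through the effect of one new point is due to Reitzner [19]. We use the normal approximation theorem of Last, Peccati and Schulte [20] and the reverse Poincaré inequality of Schulte and Trapp [21]. Other borrowed ideas are credited where they appear.

Section II sets up the problem and Section III states the results. Section IV develops the inequality for caps. Sections V and VI prove the two theorems, Section VII gives an extremal example, and Section VIII concludes.

## II. Problem statement: random polytopes and sensitivity to the arrival of a new point

Let $d\ge2$, let $x_1,\dots,x_n$ be independent with an absolutely continuous law $P$ on $\mathbb R^d$, and let $\Pi_n$ be their convex hull. Thus $\Pi_n$ is the set of budgets $b$ for which
$$\sum_i\theta_ix_i=b,\qquad \sum_i\theta_i=1,\qquad \theta\ge0$$
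is feasible. A new point enlarges this set with probability
$$V=P(\mathbb R^d\setminus\Pi_n),$$
which plays the role of the sensitivity index of [1].

For $0\le k\le d-1$, let $F_k$ be the number of $k$-dimensional faces of $\Pi_n$. To treat $V$ in the same way, put $F_d=nV$. Finally, let
$$N=\mathbb E F_0 .$$
Efron's identity [2] says that $N/n$ is the mean of $V$ for a sample of size $n-1$. We want to show that $N$ also governs the fluctuations of $F_0,\dots,F_d$.

We write $\widehat F=(F-\mathbb EF)/\sqrt{\operatorname{Var}F}$. The standard normal distribution function is $\Phi$, and
$$d_K(F)=\sup_t|\mathbb P\{F\le t\}-\Phi(t)|.$$

## III. Main results: variance and normal approximation

**Assumption 1.** The density of $P$ lies between $f/\kappa$ and $\kappa f$, where $\kappa\ge1$ and $f$ is a probability density such that $f^{-1/(d+1)}:\mathbb R^d\to(0,+\infty]$ is convex.

Every log-concave density qualifies, since the exponential of a convex function is convex. So do Student densities with at least one degree of freedom, and Pareto densities proportional to $(1+\sum_jx_j)^{-\beta}$ on the positive orthant with $\beta\ge d+1$. Restrictions of these densities to convex sets qualify as well.

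The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide positive constants depending only on $d$ and $\kappa$. The same convention applies to $c$, $C$ and $n_0$.

**Theorem 1.** *Under Assumption 1, there is $\gamma>0$, depending only on $d$, such that for all $n\ge n_0$ and $k=0,\dots,d$,*
$$\mathbb EF_k\asymp\operatorname{Var}F_k\asymp N, \tag{1}$$
$$d_K(\widehat F_k)\lesssim N^{-\gamma}, \tag{2}$$
$$d_K\!\left(\frac{F_0-nV}{\sqrt{F_0}}\right)\lesssim N^{-\gamma}. \tag{3}$$

**Theorem 2.** *If in addition $f$ is log-concave, then $N\gtrsim(\log\log n)^{d-1}$ for $n\ge n_0$. This order is attained by the density proportional to $e^{-\|x\|_\infty}$.*

The proofs are given in Sections V–VII.

Theorem 1 characterizes asymptotic normality within the class: **$\widehat F_k$ converges to the standard normal law if and only if $N\to\infty$.** Sufficiency is (2). For necessity, $F_k\ge0$ and (1) give $\widehat F_k\ge-C\sqrt N$, which excludes a normal limit along any subsequence on which $N$ is bounded. The law $P$ may change with $n$, provided $d$ and $\kappa$ are fixed.

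By Theorem 2, the central limit theorem holds uniformly over all log-concave laws. By (3), the observable interval $(F_0\pm z\sqrt{F_0})/n$ then contains $V$ with probability tending to $2\Phi(z)-1$, again uniformly.

**Remark 1.** The condition $N\to\infty$ also occurs with heavy tails. The uniform law on the spherical wedge of [26] projects to a Cauchy law restricted to a halfspace, and its expected number of facets has order $\log n$. Theorem 1 therefore gives a central limit theorem for that model. For special models such as the Gaussian one, earlier results have explicit exponents, which we do not claim to improve.

## IV. Preliminary results

Put $q=d+1$. In this section $K\subset\mathbb R^q$ is any convex body of volume one. We write $|S|$ for the volume of a set and $\#S$ for its cardinality.

### A. Preliminary results based on convexity

A *cap* is the intersection of $K$ with a closed halfspace. For $y\in K$, let $v(y)$ be the least volume of a cap containing $y$. The function $v$ is continuous, is positive exactly on the interior of $K$, and has convex upper level sets.

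Let $\mathcal L$ be the set of affine functions $\ell$ with $\min_K\ell=1$. These are our dual variables. Define
$$C_\ell(r)=\{y\in K:\ell(y)\le r\},\qquad I_\ell=C_\ell(3/2),\quad C_\ell=C_\ell(2),\quad O_\ell=C_\ell(3).$$
Every cap of positive volume is some $C_\ell$. If $y_0$ minimizes $\ell$ on $K$, convexity gives
$$C_\ell(r')-y_0\subset\frac{r'-1}{r-1}\,\big(C_\ell(r)-y_0\big),\qquad 1<r\le r'. \tag{4}$$
Hence $|O_\ell|\le2^q|C_\ell|\le4^q|I_\ell|$. It also follows that every affine function $g$ satisfies
$$|g|\le2\ell\max_{C_\ell}|g|\quad\text{on }K. \tag{5}$$

Call $\ell,m\in\mathcal L$ *neighbors* if $3/4\le\ell/m\le4/3$ on $K$. In that case
$$I_\ell\subset C_m\subset O_\ell. \tag{6}$$
A subset of $\mathcal L$ is *separated* if no two distinct members are neighbors.

By John's theorem there are a point $z_\ell$ and a centered ellipsoid $E_\ell$ with
$$z_\ell+E_\ell\subset C_\ell\subset z_\ell+qE_\ell.$$
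The *core* of $C_\ell$ is $Z_\ell=z_\ell+\frac12E_\ell$. A halfspace containing $y\in Z_\ell$ contains half of $y+\frac12E_\ell\subset K$. Therefore, for a constant $0<c_0\le3^{-q}$,
$$|Z_\ell|\asymp|C_\ell|,\qquad c_0|C_\ell|<v\le|C_\ell|\quad\text{on }Z_\ell. \tag{7}$$

### B. Preliminary results based on duality

Identify affine functions with their coefficient vectors in $\mathbb R^{q+1}$. To $\ell\in\mathcal L$ attach the cell
$$Q_\ell=\{\ell+g:\ |g|\le1/16\text{ on }C_\ell\}.$$
By (5), its members lie between $7\ell/8$ and $9\ell/8$ on $K$. The cells of a separated set are therefore disjoint. Comparing $C_\ell$ with its John ellipsoid gives $|Q_\ell|\asymp1/|C_\ell|$.

**Lemma 1.** *Let $y$ be interior to $K$. A separated set has at most $Ct/v(y)$ members with $\ell(y)\le6$ and $|C_\ell|\le t$.*

*Proof.* The cells of these members lie in $\{g: g\ge0\text{ on }K,\ g(y)\le7\}$. Writing $g=s(1-\langle\theta,\cdot-y\rangle)$ shows that the volume of this set is a constant times that of the polar body $(K-y)^\circ$. It suffices to prove $|(K-y)^\circ|\lesssim1/v(y)$.

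Let $\theta_0+E$ be the John ellipsoid of $(K-y)^\circ$. For $z\in K$,
$$\langle\theta_0,z-y\rangle+\max_{\theta\in E}\langle\theta,z-y\rangle\le1.$$
The cap $\{z\in K:\langle\theta_0,z-y\rangle\ge0\}$ thus lies in $y+E^\circ$. Hence $v(y)\le|E^\circ|\asymp1/|(K-y)^\circ|$. ∎

In particular, a separated set whose cap volumes are bounded below is finite. Indeed, by (7) its cores have volumes bounded below and bounded overlap.

The next estimate is classical in one dimension; see [23] for versions along complex rays. We include the short interpolation proof.

**Lemma 2.** *Let $U,W\subset\mathbb R^j$ be measurable, with $W$ bounded and $\langle u,w\rangle\ge0$ on $U\times W$. The operator with kernel $e^{-\langle u,w\rangle}$ maps $L^2(W)$ to $L^2(U)$ with norm at most $(2\pi)^{j/2}$.*

*Proof.* By exhaustion we may assume $U$ bounded. For unit vectors $\psi\in L^2(U)$ and $\varphi\in L^2(W)$, set
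$$h(\zeta)=\iint e^{-\zeta\langle u,w\rangle}\psi(u)\varphi(w)\,du\,dw.$$
This function is entire and bounded on $\operatorname{Re}\zeta\ge0$. Plancherel's theorem gives $|h(is)|\le(2\pi/|s|)^{j/2}$ for real $s\ne0$.

Thus $\zeta^jh(\zeta)^2$ has polynomial growth in the right half-plane and modulus at most $(2\pi)^j$ on its boundary. The Phragmén–Lindelöf theorem gives the same bound at $\zeta=1$. ∎

**Proposition 1.** *Let $\mathcal S$ be finite and separated, let $b_\ell\ge0$, and put $\Psi=\sum_{\ell\in\mathcal S}b_\ell\,\ell^{-(q+1)}$. Then*
$$\int_K\Psi^2\lesssim\sum_\ell b_\ell^2|C_\ell|.$$

*Proof.* Apply Lemma 2 with
$$U=\{s(1,y):s>0,\ y\in K\},\qquad W=\bigcup_\ell Q_\ell,\qquad \varphi=\sum_\ell\frac{b_\ell}{|Q_\ell|}\mathbf 1_{Q_\ell}.$$
The cells are disjoint, so $\|\varphi\|_2^2\asymp\sum b_\ell^2|C_\ell|$. The transform of $\varphi$ at $s(1,y)$ is at least $H(s,y)=\sum b_\ell e^{-2s\ell(y)}$. Consequently,
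$$\int_K\int_0^\infty H(s,y)^2s^q\,ds\,dy\lesssim\sum b_\ell^2|C_\ell|.$$
Since $\ell\ge1$ on $K$,
$$\Psi(y)\lesssim q!\sum_\ell b_\ell(1+2\ell(y))^{-(q+1)}=\int_0^\infty e^{-s}H(s,y)s^q\,ds.$$
The Cauchy–Schwarz inequality in $s$ finishes the proof. ∎

A central limit theorem needs slightly more than a second moment. We gain it by an argument modeled on Widman's hole-filling technique [22].

**Lemma 3.** *There is $\alpha\in(0,1]$, depending only on $q$, with the following property. If in Proposition 1 every $|C_\ell|$ is at least $t$, then for all $s>0$,*
$$J(s):=\int_{\{v\le s\}}\Psi^2\lesssim(s/t)^\alpha\sum_\ell b_\ell^2|C_\ell|.$$

*Proof.* For $s>t$ use Proposition 1. Let $s\le t$, and let $\mathcal M$ be a maximal separated subset of $\{m\in\mathcal L:|C_m|=s\}$. Fix $\ell\in\mathcal S$ and an interior point $y$ with $v(y)\le c_0s$. We claim that some $m\in\mathcal M$ satisfies
$$m(y)\le4,\qquad \ell\le5\ell(y)\quad\text{on }C_m. \tag{8}$$

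Choose $g\in\mathcal L$ with $y\in C_g$ and $|C_g|=v(y)$. Put $\tilde\ell=1+(\ell-1)/\ell(y)$, so that $\tilde\ell\in\mathcal L$ and $\tilde\ell(y)\le2$. For $\theta\in[0,1]$, define
$$m_\theta=\tilde\ell+\theta(g-1)-c_\theta,$$
where the constant $c_\theta$ makes $\min_Km_\theta=1$. Then $c_\theta\ge0$, and evaluation at $y$ gives $c_\theta\le2$. Hence $m_\theta(y)\le3$ and $\tilde\ell\le m_\theta+2$ on $K$.

We have $C_{m_0}\supset C_\ell$, so $|C_{m_0}|\ge s$. Also $C_{m_1}\subset C_g(4)$, so $|C_{m_1}|\le3^qv(y)\le s$. The volume $|C_{m_\theta}|$ is continuous in $\theta$, because each set $\{m_\theta=2\}$ is null. It therefore equals $s$ for some $\theta$.

Let $m\in\mathcal M$ be a neighbor of this $m_\theta$. Then $m(y)\le4$, and $\tilde\ell\le8/3+2\le5$ on $C_m$. Since $\ell\le\ell(y)\tilde\ell$, this proves (8).

Summing over $\ell$ gives, almost everywhere on $\{v\le c_0s\}$,
$$\Psi(y)\lesssim\sum_{m\in\mathcal M}\Big(\inf_{C_m}\Psi\Big)\,m(y)^{-(q+1)}.$$
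Proposition 1, applied to $\mathcal M$, now yields
$$J(c_0s)\lesssim\sum_m|C_m|\inf_{C_m}\Psi^2\lesssim\sum_m\int_{Z_m}\Psi^2.$$
By (7) and Lemma 1, these cores lie in $\{c_0s<v\le s\}$ and have bounded overlap. Thus $J(c_0s)\le C\,(J(s)-J(c_0s))$, that is,
$$J(c_0s)\le\frac C{C+1}J(s).$$
Iterate from $s=t$ and bound $J(t)$ by Proposition 1. ∎

**Proposition 2.** *Let $p=2+\alpha/2$. For every finite separated $\mathcal S$, all real $b_\ell$ and $r\in\{2,p\}$,*
$$\int_K\Big|\sum_{\ell\in\mathcal S}b_\ell\mathbf 1_{O_\ell}\Big|^r\lesssim\sum_{\ell\in\mathcal S}|b_\ell|^r|C_\ell|.$$

*Proof.* Give the index $\ell$ the weight $|C_\ell|$. Let
$$\mathcal S_j=\{\ell\in\mathcal S:2^{-j-1}<|C_\ell|\le2^{-j}\},\qquad K_h=\{2^{-h-1}<v\le2^{-h}\}.$$
Consider the operators
$$R_{j,k}b=\mathbf 1_{K_{j+k}}\sum_{\ell\in\mathcal S_j}b_\ell\mathbf 1_{O_\ell}.$$
They vanish for $k<-q$, since $v\le2^q|C_\ell|$ on $O_\ell$.

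By Lemma 1, the $L^\infty$ norm of $R_{j,k}$ is $O(2^k)$. By Lemma 3 and $\mathbf 1_{O_\ell}\lesssim\ell^{-(q+1)}$, its $L^2$ norm is $O(2^{-\alpha k/2})$. The Riesz–Thorin theorem bounds its $L^r$ norm by
$$C\,2^{k(r-2-\alpha)/r}.$$
For fixed $k$, distinct values of $j$ use disjoint coefficients and disjoint sets $K_{j+k}$. The same bound therefore holds for $\sum_jR_{j,k}$. It is summable over $k\ge-q$ because $r<2+\alpha$. ∎

## V. Proof of Theorem 1

### A. Lifting and discretization of the dual variables

Let $K$ be the closure of
$$\{(\tau,\tau x):\ x\in\mathbb R^d,\ \tau>0,\ \tau^q\le qf(x)\}\subset\mathbb R^q.$$
This is the ratio-of-uniforms body of $f$. It is convex because the perspective $(\tau,w)\mapsto\tau f(w/\tau)^{-1/q}$ is convex.

The Jacobian of $(\tau,x)\mapsto(\tau,\tau x)$ is $\tau^d$. Hence $|K|=1$, so $K$ is bounded, and $\pi(\tau,w)=w/\tau$ maps Lebesgue measure on $K$ to $\mu=f\,dx$. Note that $0\in K$ and $\tau\ge0$ on $K$.

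Let $\tilde P$ be the law on $K$ with density $(dP/d\mu)\circ\pi$. This density lies in $[1/\kappa,\kappa]$, and $\pi$ maps $\tilde P$ to $P$. We generate the sample by projecting independent points of law $\tilde P$. Let $Y_m$ be the set of the first $m$ such points. Let $\eta$ be a Poisson process with intensity $\lambda=n\tilde P$.

A halfspace $H\subset\mathbb R^d$ lifts to a cap $K\cap\{a\ge0\}$ of volume $\mu(H)$, with $a$ linear. If this volume is positive, the cap is $C_\ell$ for $\ell=2-a/\max_Ka$. These functions belong to
$$\mathcal L_0=\{\ell\in\mathcal L:\ell(0)=2\}.$$
The cap $K$ itself is represented by $a=\tau$. Translating a halfspace shows that a lifted cap of volume less than $1/n$ lies in one of volume $1/n$. Likewise, a lifted cap of volume at least $1/n$ contains one of volume $1/n$.

Fix two finite families:

- $\mathcal N$ is a maximal separated subset of $\{\ell\in\mathcal L_0:|C_\ell|\ge1/n\}$. Write $T_\ell=n|C_\ell|\ge1$.
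- $\mathcal G$ is a maximal subset of $\{g\in\mathcal L_0:|C_g|=1/n\}$ with pairwise disjoint cores. Write $M=\#\mathcal G\ge1$.

Suppose $g\in\mathcal G$ and $y\in O_\ell\cap Z_g$. Then $2y-z_g\in K$, so $\ell(z_g)\le2\ell(y)\le6$. Lemma 1 and (7) give
$$\#\{\ell\in\mathcal N:T_\ell\le T,\ O_\ell\cap Z_g\ne\emptyset\}\lesssim T. \tag{9}$$
Each $C_\ell$ with $\ell\in\mathcal N$ contains a lifted cap of volume $1/n$. By maximality, the core of that cap meets some $Z_g$. Therefore
$$\#\{\ell\in\mathcal N:T_\ell\le T\}\lesssim TM. \tag{10}$$

We also need the rough bound
$$M\lesssim n^{1-1/q}. \tag{11}$$
To see it, let $z+E$ be the John ellipsoid of $K$. Each point of $z+(1-s)(K-z)$ is the center of a translate of $sE$ inside $K$, so $v\gtrsim s^q$ there. Hence $|\{v\le1/n\}|\lesssim n^{-1/q}$. This set contains $M$ disjoint cores of volume $\asymp1/n$.

### B. Sensitivity to one or two new points

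For finite sets $\sigma,Y\subset K\cap\{\tau>0\}$, define the dual feasible set
$$\Lambda(\sigma;Y)=\{a\text{ linear}:\ a=0\text{ on }\sigma,\ a<0\text{ on }Y\setminus\sigma\}.$$
Each sample point is now a constraint. Let $\chi(\sigma;Y)$ be the indicator that this set is nonempty, and put
$$F_k(Y)=\sum_{\sigma\subset Y,\ \#\sigma=k+1}\chi(\sigma;Y)\quad(k<d),\qquad F_d(Y)=\int\chi(\{z\};Y)\,\lambda(dz).$$
By separation, $F_k(Y_n)$ is almost surely the variable $F_k$ of Section II.

Call $\ell\in\mathcal N$ *live* if $T_\ell\le2^q$ or $\#(Y\cap I_\ell)\le d$. We use the following fact:
$$1\le\#\sigma\le d,\ \ a\in\Lambda(\sigma;Y)\quad\Longrightarrow\quad K\cap\{a\ge0\}\subset O_\ell\ \text{ for some live }\ell. \tag{12}$$
Indeed, this cap is a lifted halfspace or all of $K$, and it contains at most $d$ points of $Y$. If its volume is at least $1/n$, take a neighbor in $\mathcal N$ and apply (6). Otherwise, first enlarge it to volume $1/n$. A neighbor then has $T_\ell\le2^q$.

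Set
$$\xi_\ell(Y)=\mathbf 1\{\ell\text{ is live}\}\,\big(T_\ell+\#(Y\cap O_\ell)\big)^d.$$
For a set $U$ of new points, write
$$D_UF(Y)=\sum_{U'\subset U}(-1)^{\#(U\setminus U')}F(Y\cup U').$$
Thus $D_\emptyset F=F$, while $D_yF$ and $D_{y,z}F$ are the first and second differences.

**Lemma 4.** *If $\#U\le2$, then*
$$|D_UF_k(Y)|\lesssim\sum_{\ell\in\mathcal N}\xi_\ell(Y)\,\mathbf 1\{U\subset O_\ell\}.$$

*Proof.* Consider the contribution of one set $\sigma\subset Y\cup U$, or of $\sigma=\{z\}$ with $z\notin Y\cup U$ when $k=d$. Put $\Lambda=\Lambda(\sigma;Y)$ and $\Lambda_y=\{a\in\Lambda:a(y)<0\}$. Suppose that no $a\in\Lambda$ is nonnegative on all of $U$. We show that the contribution vanishes.

- If $U\subset\sigma$, then $\Lambda$ is empty.
- If $U\setminus\sigma=\{y\}$, then $\Lambda_y=\Lambda$, and the two terms cancel.
- If $U\setminus\sigma=\{y,y'\}$, the contribution is
$$\mathbf 1_{\Lambda\ne\emptyset}-\mathbf 1_{\Lambda_y\ne\emptyset}-\mathbf 1_{\Lambda_{y'}\ne\emptyset}+\mathbf 1_{\Lambda_y\cap\Lambda_{y'}\ne\emptyset}.$$
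The relatively open sets $\Lambda_y$ and $\Lambda_{y'}$ cover the convex set $\Lambda$. If both are nonempty, they intersect by connectedness. Otherwise one is empty and the other is $\Lambda$. In both cases the sum is zero.

By (12), a nonzero contribution therefore requires $\sigma\cup U\subset O_\ell$ for a live $\ell$. For each $\ell$, the number of such sets $\sigma$ is $O(\xi_\ell)$. When $k=d$, use $\lambda(O_\ell)\lesssim T_\ell$ instead. ∎

Let $Y$ be $\eta$, or $Y_m$ with $n/2\le m\le2n$. The counts in $I_\ell$ and $O_\ell$ are Poisson or binomial with mean $\asymp T_\ell$. So $\ell$ is live with probability $O(e^{-cT_\ell})$, and Cauchy–Schwarz gives
$$\|\xi_\ell(Y)\|_4\lesssim w_\ell:=e^{-c_1T_\ell}$$
for a constant $c_1>0$. By (10), $\sum_\ell w_\ell T_\ell\lesssim M$. Define
$$A(y)=\sum_\ell w_\ell\mathbf 1_{O_\ell}(y),\qquad B(y,z)=\sum_\ell w_\ell\mathbf 1_{O_\ell}(y)\mathbf 1_{O_\ell}(z).$$

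From now on, $F$ is one of $F_0,\dots,F_d$ or $F_0-F_d$. Lemma 4 gives
$$\|F(Y)\|_4\lesssim M,\qquad\|D_yF(Y)\|_4\lesssim A(y),\qquad\|D_{y,z}F(Y)\|_4\lesssim B(y,z). \tag{13}$$
Direct integration for $r=1$, and Proposition 2 otherwise, give
$$\int A^r\,d\lambda\lesssim M\quad(r=1,2,p),\qquad \int B(y,z)^2\lambda(dy)\lesssim\sum_\ell w_\ell^2T_\ell\mathbf 1_{O_\ell}(z)\lesssim A(z). \tag{14}$$

The adjoint of Proposition 2 for $r=2$ reads
$$\sum_\ell T_\ell^{-1}\Big(\int_{O_\ell}h\,d\lambda\Big)^2\lesssim\int h^2d\lambda.$$
Using the proposition, then $w_\ell^2T_\ell\lesssim T_\ell^{-1}$, and then the adjoint, we obtain
$$\int\Big(\int B(y,z)A(y)\lambda(dy)\Big)^2\lambda(dz)\lesssim\sum_\ell w_\ell^2T_\ell\Big(\int_{O_\ell}A\,d\lambda\Big)^2\lesssim M. \tag{15}$$

### C. Means and variances

A point of $Z_g$ projects outside the hull of any sample that avoids $C_g$. Since $\tilde P(C_g)\le\kappa/n$, each of $Y_{n-1}$, $Y_n$ and $\eta$ avoids $C_g$ with probability $\gtrsim1$. Summing over the disjoint cores gives $\mathbb EF_0,\mathbb EF_d\gtrsim M$, for both $Y_n$ and $\eta$.

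For $k<d$, every vertex of $\Pi_n$ lies in a $k$-face, and each such face has at most $d$ vertices. Thus $F_k(Y_n)\ge F_0(Y_n)/d$. Together with (13), this proves
$$\mathbb EF_k(Y_n)\asymp M\asymp N. \tag{16}$$

Until Section V-E, all functionals are evaluated at $\eta$. Put
$$S_1=\mathbb E\int(D_yF)^2d\lambda,\qquad S_2=\mathbb E\iint(D_{y,z}F)^2d\lambda^2.$$
Both are $O(M)$ by (13) and (14). The Fock space representation [20, Section 2] provides numbers $a_j\ge0$, $j\ge1$, such that
$$\operatorname{Var}F=\sum a_j,\qquad S_1=\sum ja_j,\qquad S_2=\sum j(j-1)a_j.$$
As in [21], Cauchy–Schwarz gives
$$\frac{S_1^2}{S_1+S_2}\le\operatorname{Var}F\le S_1. \tag{17}$$
To bound $S_1$ from below we use local configurations, in the spirit of [4], [9].

**Lemma 5.** *For every $g\in\mathcal G$ and $0\le k\le d$,*
$$\int_{Z_g}\mathbb E(D_yF_k)^2\lambda(dy)\gtrsim1.$$

*Proof.* Choose linear coordinates in which $E_g$ is the unit ball, identify linear functionals with vectors, and write $z=z_g$. The origin belongs to $C_g$ and lies on its bounding hyperplane. Hence $1\le\|z\|\le q$, and $C_g$ lies in the ball of radius $2q$ about the origin.

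*Step 1: functionals negative outside $O_g$.* Let $a$ and $a'$ be the positive multiples of $2-g$ and $\tau$ that equal $1$ at $z$. Both are nonnegative on $z+E_g$, so both have norm at most one. Since $g(z)\ge1$, we have $a\le2-g<-g/3$ on $K\setminus O_g$.

Put $\delta=1/(12q)$. By (5), a linear functional $u$ of norm at most $\delta$ satisfies $|u|\le g/3$ on $K$. Thus $a-a'+u<0$ on $K\setminus O_g$. This set is nonempty for large $n$, so $a\ne a'$.

The vectors $e_0=z/\|z\|$ and $e_1=(a-a')/\|a-a'\|$ are orthonormal. Since $\|a-a'\|\le2$, every functional within $\delta/2$ of $e_1$ is negative on $K\setminus O_g$.

*Step 2: a likely event.* The process $\eta$ avoids $O_g$ with probability $\gtrsim1$. By (9), the variable
$$\Xi=\sum_{\ell:\,O_\ell\cap Z_g\ne\emptyset}\xi_\ell(\eta)$$
has bounded mean. For a large constant $C_1$, Markov's inequality shows that
$$\Omega=\{\eta\cap O_g=\emptyset,\ \Xi\le C_1\}$$
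has probability $\gtrsim1$.

*Step 3: new vertices.* Fix an integer $m>d(C_1+1)$ and put $\varepsilon=\delta/16$. In the $(d-1)$-dimensional space orthogonal to $e_0,e_1$, fix distinct vectors $u_1,\dots,u_m$ of norm less than $\varepsilon$ such that the points
$$y_j^*=\|z\|\big(e_0+(\varepsilon^2-\|u_j\|^2)e_1+u_j\big)$$
span $\mathbb R^q$. Up to isometry, this choice depends only on $d$ and $m$. These points lie in the interior of $Z_g$.

Let $\rho=\frac12\min_{i\ne j}\|u_i-u_j\|^2$ and
$$\omega_j=e_1+2u_j-(\varepsilon^2+\|u_j\|^2-\rho)e_0.$$
Then $\|\omega_j-e_1\|\le\delta/2$ and $\omega_j(y_i^*)=\|z\|(\rho-\|u_i-u_j\|^2)$.

Consequently, there are disjoint balls $B_j\subset Z_g$ about the points $y_j^*$, of radius $\asymp1$, such that for every choice of $y_j\in B_j$:

- $\omega_j(y_j)>0$, and $\omega_j(y_i)<0$ for $i\ne j$;
- $e_1(y_j)>0$ for all $j$;
- $\lambda(\operatorname{conv}\{0,y_1,\dots,y_m\})\gtrsim1$.

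Also $\lambda(B_j)\asymp1$.

On $\Omega$, the functionals $e_1$ and $\omega_j$ are negative on $\eta$. Add $y_1,\dots,y_m$ to $\eta$. The polytope in the last item is absorbed into the cone generated by the sample, and it met the old cone only at the origin. So $F_d$ decreases by at least a constant.

Each $\pi y_j$ becomes a vertex, so for $k<d$ at least $m/d$ new $k$-faces appear. An old face can disappear only if each of its dual solutions is nonnegative at some $y_j$. By (12), at most $\Xi\le C_1$ faces disappear. Thus $F_k$ increases by at least one.

*Step 4: single additions.* In either case, on $\Omega$,
$$\sum_{j=1}^m\big(D_{y_j}F_k(\eta\cup\{y_1,\dots,y_{j-1}\})\big)^2\gtrsim1.$$
Integrate over $B_1\times\dots\times B_m$ and take expectations. For any $h\ge0$,
$$\mathbb E\Big[\mathbf 1\{\eta\cap O_g=\emptyset\}\int_{B_1\times\dots\times B_{j-1}}h(\eta\cup\{y_1,\dots,y_{j-1}\})\,d\lambda^{j-1}\Big]\le\mathbb Eh(\eta).$$
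Indeed, the left side is the expectation of $h(\eta)$ restricted to the event that $\eta\cap O_g$ consists of one point in each of $B_1,\dots,B_{j-1}$. Taking $h=(D_{y_j}F_k)^2$ in the $j$th term proves the lemma. ∎

Summing over $\mathcal G$ gives $S_1\gtrsim M$. By (17), $\operatorname{Var}F_k(\eta)\asymp M$.

For $F_0-F_d$ we use an identity from [24], [25]. Put $\chi_y=\chi(\{y\};\eta)$. Mecke's formula gives $\mathbb E(F_0-F_d)=0$ and, on expanding the square,
$$\mathbb E(F_0-F_d)^2=\mathbb E\int\chi_y\,\lambda(dy)+\mathbb E\iint D_z\chi_y\,D_y\chi_z\,d\lambda^2.$$
If the last integrand is nonzero, adding $\pi y$ or $\pi z$ produces the same hull, with that point as its only new vertex. Then $\pi y=\pi z$, which happens only on a null set. Therefore
$$\operatorname{Var}(F_0-F_d)=\mathbb EF_0(\eta)=:M'\asymp M. \tag{18}$$

### D. Normal approximation

Let $d_W(G)$ be the Wasserstein distance from $G$ to the standard normal law. We use [20, Theorem 1.1] in the following form, obtained from it by Hölder's inequality. Suppose a Poisson functional $G$ has mean zero and variance one. Suppose also that $\|D_yG\|_4\le a(y)$, with $a\in L^2(\lambda)$, and $\|D_{y,z}G\|_4\le b(y,z)$. Then
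$$d_W(G)\le4\Big\|\int b(y,\cdot)a(y)\lambda(dy)\Big\|_{L^2(\lambda)}+\Big\|\int b(y,\cdot)^2\lambda(dy)\Big\|_{L^2(\lambda)}+\int a^3d\lambda. \tag{19}$$

Bounds (2) and (3) are trivial for bounded $M$, so in proving them we assume $M$ large. We have no third-moment bound for $A$, so we average out the points in $W=\{A>\sqrt M\}$. Put
$$F^\circ=\mathbb E[F\mid\eta\setminus W].$$
The upper bound in (17), applied conditionally to $\eta\cap W$, gives
$$\mathbb E(F-F^\circ)^2\lesssim\int_WA^2d\lambda\lesssim M^{1-(p-2)/2}.$$
In particular, $\operatorname{Var}F^\circ\asymp M$.

The differences of $F^\circ$ vanish when an argument lies in $W$. Otherwise they are conditional expectations of the differences of $F$, so they satisfy (13).

Apply (19) to $\widehat{F^\circ}$. By (14) and (15), the first two terms are $O(M^{-1/2})$. Since $p<3$, the third is at most
$$CM^{-3/2}\int_{K\setminus W}A^3d\lambda\lesssim M^{-(p-2)/2}.$$

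Any two variables with finite positive variances satisfy
$$\|\widehat G-\widehat{G'}\|_2\le\frac{2\|G-G'\|_2}{\sqrt{\operatorname{Var}G}}. \tag{20}$$
Hence
$$d_W\big(\widehat{F(\eta)}\big)\lesssim M^{-(p-2)/4}. \tag{21}$$

### E. Return to a fixed sample size

Let $2n/3\le m<m'\le4n/3$ and $\Delta=F(Y_{m'})-F(Y_m)$. The Efron–Stein inequality, conditionally on $Y_m$, and (13)–(14) give
$$\mathbb E\operatorname{Var}(\Delta\mid Y_m)\le(m'-m)\int\mathbb E\big(D_yF(Y_{m'-1})\big)^2\tilde P(dy)\lesssim(m'-m)\frac Mn.$$
Telescoping and Minkowski's inequality give
$$\|\mathbb E[\Delta\mid Y_m]\|_2\le\sum_{j=m}^{m'-1}\int\|D_yF(Y_j)\|_2\,\tilde P(dy)\lesssim(m'-m)\frac Mn.$$

Realize $\eta$ as $Y_\nu$, with $\nu$ an independent Poisson variable of mean $n$. The event $|\nu-n|>n/3$ contributes an exponentially small amount, since $|F(Y_m)|\lesssim(n+m)^d$. Using (11), we obtain
$$\mathbb E\big(F(\eta)-F(Y_n)\big)^2\lesssim\frac M{\sqrt n}+\frac{M^2}n\lesssim Mn^{-1/q}. \tag{22}$$
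This estimate does not require $M$ large. For $n\ge n_0$ it gives $\operatorname{Var}F_k(Y_n)\asymp M$, which with (16) proves (1).

Since $M\lesssim n$, estimates (20)–(22) bound $d_W(\widehat{F_k(Y_n)})$ by a negative power of $M$. The standard inequality $d_K\le2\sqrt{d_W}$ then proves (2).

By (18), (21) and (22), the same type of bound holds for $(F_0-F_d)(Y_n)/\sqrt{M'}$. Moreover, $\|F_0(Y_n)-M'\|_2\lesssim\sqrt M$. Thus
$$|F_0(Y_n)/M'-1|\le M^{-1/4}$$
except with probability $O(M^{-1/2})$. Finally, $\sup_t|\Phi(t\sqrt{1\pm s})-\Phi(t)|\lesssim s$ for $0\le s\le1/2$. Replacing $M'$ by $F_0(Y_n)$ therefore proves (3), after decreasing $\gamma$ if necessary. ∎

## VI. Proof of the lower bound in Theorem 2

We use the following result of Bárány and Larman [18, Theorem 2]. For every convex body $L\subset\mathbb R^d$ and $0<t\le t_0(d)$, the union of its caps of volume $t|L|$ has volume at least
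$$c_d\,t\,(\log(1/t))^{d-1}|L|. \tag{23}$$
We will cover such a union, with $t\asymp1/\log n$, by $O(M)$ caps of comparable volume.

Keep the notation of Section V, and put
$$K'=\{v\ge7^q/n\},\qquad L=\pi(K').$$
By (7), there is a constant $C_2>1$ such that $K'$ contains the core of every cap of volume at least $C_2/n$. For large $n$, the set $L$ is therefore a convex body that meets every halfspace of $\mu$-measure at least $C_2/n$.

Fix a direction $\theta$. Let $r_1<r_2<r_3$ be the values at which $\mu\{\langle\theta,x\rangle\ge r\}$ equals $1/2$, $C_2/n$ and $1/n$. This tail function is log-concave by Prékopa's theorem. Hence
$$r_3-r_2\le\varepsilon(r_2-r_1),\qquad\varepsilon=\frac{\log C_2}{\log(n/(2C_2))}.$$

For $\ell\in\mathcal L_0$, write $\bar\ell(x)=\ell(1,x)-2$. Let $g\in\mathcal L_0$ represent the halfspace $\{\langle\theta,x\rangle\ge r_3\}$, so that $\bar g$ is a positive multiple of $r_3-\langle\theta,x\rangle$. The body $L$ meets both $\{\langle\theta,x\rangle\ge r_2\}$ and $\{\langle\theta,x\rangle\le r_1\}$. With $h=\min_L\bar g$ and $w=\max_L\bar g-h$, it follows that
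$$h\le\varepsilon w. \tag{24}$$

Let $\ell\in\mathcal N$ be a neighbor of $g$. Then $T_\ell\le2^q$ and $|C_\ell(4)|\le6^q/n$, so $\ell>4$ on $K'$. The neighbor relation gives $(\ell-2)/2\le g-2\le2(\ell-2)$ on $K'$. These inequalities compare linear functions, so they pass to the projection:
$$0<\bar\ell/2\le\bar g\le2\bar\ell\quad\text{on }L. \tag{25}$$

Put $t=d\varepsilon$, and choose $\rho$ so that $L\cap\{\bar g\le\rho\}$ has volume $t|L|$. Every hyperplane section of $L$ has area at most $d|L|$ divided by the width of $L$ in the normal direction. Hence $t\le d(\rho-h)/w$, and (24) gives $\rho\ge2h$. By (25),
$$L\cap\{\bar g\le\rho\}\subset L\cap\{\bar\ell\le2\rho\}\subset L\cap\{\bar g\le4\rho\}.$$
Since $4\rho-h\le7(\rho-h)$, the dilation argument of (4) bounds the last volume by $7^dt|L|$.

The direction $\theta$ was arbitrary. Thus every cap of $L$ of volume $t|L|$ lies in a set $L\cap\{\bar\ell\le s\}$ of volume at most $7^dt|L|$, with $T_\ell\le2^q$. For a fixed $\ell$ these sets are nested, and by (10) there are $O(M)$ choices of $\ell$. Comparison with (23) gives
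$$N\asymp M\gtrsim(\log(1/t))^{d-1}\asymp(\log\log n)^{d-1}.\qquad∎$$

## VII. Illustrative example: a log-concave law with the fewest vertices

We complete the proof of Theorem 2. Let $P$ have density proportional to $e^{-\|x\|_\infty}$. We use the classical observation [27] that a point lies in the convex hull of a set if each of the $2^d$ orthants based at that point meets the set.

Let $\rho=\|x\|_\infty$. Each orthant based at $x$ contains a box with side lengths $s_j=1+\rho-|x_j|$ that lies in the cube $[-\rho-1,\rho+1]^d$. Its probability is therefore at least $ce^{-\rho}\prod_js_j$.

By symmetry, it suffices to integrate over points with nonnegative coordinates and $x_d=\rho$. Then $s_d=1$, and
$$N\lesssim\int_0^\infty\int_{[1,1+\rho]^{d-1}}ne^{-\rho}\exp\big(-cne^{-\rho}s_1\cdots s_{d-1}\big)\,ds\,d\rho.$$
The range $\rho>2\log n$ contributes $O(1)$. On the remaining range, integrating first in $\rho$ gives
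$$N\lesssim1+\int_{[1,\,1+2\log n]^{d-1}}\frac{ds}{s_1\cdots s_{d-1}}\lesssim(\log\log n)^{d-1}.$$
This matches the lower bound. By Theorem 1, every face number in this example is asymptotically normal, with mean and variance of order $(\log\log n)^{d-1}$. ∎

## VIII. Concluding remarks

For densities comparable to one with $f^{-1/(d+1)}$ convex, the expected number of vertices determines the order of the variance of every face number and of the probability content. It also decides whether these quantities are asymptotically normal. For log-concave densities they always are.

Three questions remain open here. The exponent $\gamma$ comes from the iteration in Lemma 3, and we have not determined its best value. We have not treated the Lebesgue volume or the intrinsic volumes of the hull for general non-uniform laws. Finally, our lifting requires the exponent $-1/(d+1)$, and we do not know whether Theorem 1 extends to densities with $f^{-1/\beta}$ convex for $d<\beta<d+1$.

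## References

[1] A. Falsone, K. Margellos, J. Zizzo, M. Prandini and S. Garatti. On the sensitivity of linear resource sharing problems to the arrival of new agents. arXiv:2109.13580, 2021.

[2] B. Efron. The convex hull of a random set of points. *Biometrika* 52, 1965.

[3] P. Groeneboom. Limit theorems for convex hulls. *Probab. Theory Related Fields* 79, 1988.

[4] M. Reitzner. Central limit theorems for random polytopes. *Probab. Theory Related Fields* 133, 2005.

[5] V. Vu. Central limit theorems for random polytopes in a smooth convex set. *Adv. Math.* 207, 2006.

[6] I. Bárány and M. Reitzner. Poisson polytopes. *Ann. Probab.* 38, 2010.

[7] J. Pardon. Central limit theorems for random polygons in an arbitrary convex set. *Ann. Probab.* 39, 2011.

[8] C. Thäle. Uniform Berry–Esseen bounds for random polygons. arXiv:2612.00369, 2026.

[9] I. Bárány and M. Reitzner. On the variance of random polytopes. *Adv. Math.* 225, 2010.

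[10] I. Bárány and V. Vu. Central limit theorems for Gaussian polytopes. *Ann. Probab.* 35, 2007.

[11] F. Besau and C. Thäle. Asymptotic normality for random polytopes in non-Euclidean geometries. *Trans. Amer. Math. Soc.* 373, 2020.

[12] F. Fodor and B. Grünfelder. Variances and central limit theorems for random beta-polytopes and in other geometric models. Preprint, 2025.

[13] J. Grote. *Large scale asymptotics for random convex hulls.* PhD thesis, Ruhr-Universität Bochum, 2018.

[14] M. Pafis and C. Pandis. Variance lower bounds for geometric functionals of rotationally invariant log-concave random polytopes. arXiv:2608.21663, 2026.

[15] Z. Kabluchko, C. Thäle and D. Zaporozhets. Beta polytopes and Poisson polyhedra: f-vectors and angles. *Adv. Math.* 374, 2020.

[16] A. J. Kinderman and J. F. Monahan. Computer generation of random variables using the ratio of uniform deviates. *ACM Trans. Math. Software* 3, 1977.

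[17] J. Leydold. Automatic sampling with the ratio-of-uniforms method. *ACM Trans. Math. Software* 26, 2000.

[18] I. Bárány and D. G. Larman. Convex bodies, economic cap coverings, random polytopes. *Mathematika* 35, 1988.

[19] M. Reitzner. Random polytopes and the Efron–Stein jackknife inequality. *Ann. Probab.* 31, 2003.

[20] G. Last, G. Peccati and M. Schulte. Normal approximation on Poisson spaces: Mehler's formula, second order Poincaré inequalities and stabilization. *Probab. Theory Related Fields* 165, 2016. arXiv:1401.7568.

[21] M. Schulte and V. Trapp. Lower bounds for variances of Poisson functionals. *Electron. J. Probab.* 29, 2024.

[22] K.-O. Widman. Hölder continuity of solutions of elliptic systems. *Manuscripta Math.* 5, 1971.

[23] A. Merzon and S. Sadov. Hausdorff–Young type theorems for the Laplace transform restricted to a ray or to a curve in the complex plane. arXiv:1109.6085, 2011.

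[24] N. Baldin and M. Reiß. Unbiased estimation of the volume of a convex body. *Stochastic Process. Appl.* 126, 2016.

[25] G. Last and I. Molchanov. Poisson hulls. *Bernoulli* 31, 2025.

[26] F. Besau, A. Gusakova, M. Reitzner, C. Schütt, C. Thäle and E. M. Werner. Spherical convex hull of random points on a wedge. *Math. Ann.* 389, 2024.

[27] J. L. Bentley, H. T. Kung, M. Schkolnick and C. D. Thompson. On the average number of maxima in a set of vectors and applications. *J. ACM* 25, 1978.
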